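\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\T}{\mathcal T}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{A criterion for weak survival of epidemics on Galton--Watson trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which offspring laws $\xi$ give the contact process on a Galton--Watson tree a phase of weak survival. For every law, we prove that the thresholds for survival and strong survival satisfy $\lambda_2=\max\{\lambda_1,\lambda_*\}$, where $\lambda_*$ is the point at which an averaged occupation time of the root diverges. We then make the criterion explicit for small thresholds. Let $\Lambda(s)$ be the largest $\lambda$ with $\E[\xi\,((e^{\lambda^2\xi}-1)/(\lambda\xi))^s]\le 1$. Apart from near ties, $\lambda_1<\lambda_2$ when $\Lambda$ peaks to the right of $s=1$, and $\lambda_1=\lambda_2$ exactly when it peaks to the left. For power laws with a large cutoff, the weak survival phase disappears as the exponent crosses $2$.
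\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In the contact process \cite{H74}, each infected vertex of a graph recovers at rate $1$ and passes the infection along each incident edge at rate $\lambda$. When only the root is infected at time $0$, there are three possibilities:
\begin{itemize}
\item (\emph{Extinction}) The infection disappears almost surely.
\item (\emph{Weak survival}) It may last forever, but almost surely there is a last time at which the root is infected.
\item (\emph{Strong survival}) With positive probability, the root is infected at arbitrarily late times.
\end{itemize}
These regimes are separated by thresholds $\lambda_1\le\lambda_2$. On regular trees of degree at least three, $\lambda_1<\lambda_2$ \cite{P92,L96,S96}.

Let $\T$ be a Galton--Watson tree with offspring law $\xi$, where $1<\E\xi<\infty$. Both thresholds are almost surely constant when $\T$ is infinite \cite{PS}. They are positive if $\xi$ has an exponential tail \cite{BNNS} and zero otherwise \cite{HD}. Pemantle and Stacey \cite{PS} found laws with $\lambda_1<\lambda_2$ and asked whether a bounded law can have $\lambda_1=\lambda_2$. The recent preprint \cite{Eq} constructs such a law and leaves the following question open.

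\begin{problem}
Characterize the offspring laws with an exponential tail for which $\lambda_1<\lambda_2$.
\end{problem}

Our first result is a necessary and sufficient condition that holds for every law. Let $L$ be the total time during which the root is infected, and let $L'$ be the same quantity for a second, independent contact process on the same tree. With $\P$ and $\E$ averaging over the tree as well as the processes, put
\[
\lambda_*=\sup\{\lambda\ge0:\ \E\min(L,L')<\infty\}.
\]

\begin{theorem}\label{thm:exact}
If the process survives weakly at rate $\lambda$, then there are $c,C>0$ such that
\[
\P(\min(L,L')\ge t)\le Ct^{-1-c}\qquad\text{for all }t>0.
\]
Consequently $\lambda_2=\max\{\lambda_1,\lambda_*\}$. In particular, $\lambda_1<\lambda_2$ if and only if $\lambda_1<\lambda_*$.
\end{theorem}

Rare finite subtrees can make $\E\min(L,L')$ infinite even when the process dies out. The theorem says that, once the process survives at all, such subtrees force strong survival. Thus the exact identity $\lambda_1=\lambda_2$ follows from the strict inequality $\lambda_*<\lambda_2$, which can be checked by estimates.

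Our second result carries this out in terms of $\xi$ alone. Let $F(a)=(e^a-1)/a$, with $F(0)=1$, and define
\begin{equation}\label{eq:chi}
w_\lambda(k)=\lambda F(\lambda^2k),\qquad \chi(\lambda,s)=\E[\xi\,w_\lambda(\xi)^s],\qquad \Lambda(s)=\sup\{\lambda:\chi(\lambda,s)\le1\}.
\end{equation}
One may think of $w_\lambda(k)$ as the mean number of infections that a vertex with $k$ children sends along one edge. Since $\chi(\lambda,\cdot)$ is convex, the function $\Lambda$ is unimodal. What matters is the side of $s=1$ on which it peaks.

\begin{theorem}\label{thm:explicit}
For every $\ep\in(0,1)$ there is $\lambda_0>0$, depending only on $\ep$, with the following property. Suppose that $\xi$ has an exponential tail, that $\Lambda(1)<\lambda_0$, and that $\Lambda(s)>(1+\ep)\Lambda(1)$ for some $s\in[\ep,2-\ep]$.
\begin{enumerate}
\item If $s>1$, then $\lambda_1<\lambda_2$.
\item If $s<1$, then $0<\lambda_1=\lambda_2$.
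\end{enumerate}
\end{theorem}

Since $\Lambda(1)\le1/\E\xi$, the condition $\Lambda(1)<\lambda_0$ holds for all laws of large mean. It also holds for laws of bounded mean with a long enough tail. The theorem locates the boundary between the two behaviors in two standard families.

\begin{corollary}\label{cor:families}
\begin{enumerate}
\item Fix $\tau>1$ with $\tau\ne2$, and let $\P(\xi=k)$ be proportional to $k^{-\tau}$ for $2\le k\le K$. For all large $K$, we have $\lambda_1<\lambda_2$ if and only if $\tau<2$.
\item Fix $\alpha\ge0$, and let $\xi$ be negative binomial with mean $m$ and shape parameter $m^{-\alpha}$. For all large $m$, we have $\lambda_1<\lambda_2$ if and only if $\alpha\le1$.
\end{enumerate}
\end{corollary}

\begin{remark}
Theorem \ref{thm:exact} covers every law, but we have no closed formula for $\lambda_*$ or $\lambda_1$. The explicit criterion is asymptotic. It does not decide laws for which $\Lambda(1)$ is not small, such as Poisson laws with mean near $1$. Nor does it decide near ties, where $\Lambda(1)$ is within a factor $1+\ep$ of the maximum of $\Lambda$ on $[\ep,2-\ep]$.
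\end{remark}

\subsection{Related works}

The contact process on Galton--Watson trees was first studied by Pemantle \cite{P92}. Pemantle and Stacey \cite{PS} determined when branching random walk on such a tree has two transitions, and showed that the contact process can behave differently. Huang \cite{Hu} proved that a weakly surviving process grows exponentially, that it dies out at $\lambda_1$, and that it does not survive strongly at $\lambda_2$. Su \cite{Su} obtained weak survival on certain Galton--Watson trees when infection rates are divided by the degree. The closest work to ours is \cite{Eq}, which first established that $0<\lambda_1=\lambda_2$ can occur. Our contribution is a criterion for when it does.

Bhamidi, Nam, Nguyen and Sly \cite{BNNS} proved $\lambda_1>0$ for exponential tails by a recursion for mean excursion times. Nam, Nguyen and Sly \cite{NNS} refined it to get $\lambda_1\sim1/\E\xi$ for concentrated laws. Fernley \cite{F} found the asymptotics of $\lambda_2$ on regular and periodic trees of large degree. He represents returns of the infection through a branch as intervals on the time line of the root, a picture that we also use.

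Functions like $\chi$ are familiar from polymers and random walks in random environments on trees \cite{DS,LP}. In that language, the two cases of Theorem \ref{thm:explicit} are weak and strong disorder. The heuristic that nearby stars multiply their lifetimes is explained in \cite{MS}.

\subsection{Main techniques}
There are three ingredients.

\vspace{2mm}
\noindent$\blacktriangleright$ \emph{Suspending recoveries, for returning infections only.} The idea of \cite{BNNS} is to forbid a vertex to recover while any descendant is infected. Its subtrees then evolve independently, and stationarity turns the mean excursion time into a product. This bounds the extinction time, so it cannot work above $\lambda_1$. We suspend recovery only while a subtree carries an infection that is going to come back. This condition looks into the future, but a resampling argument restores the renewal structure and the product formula. A return must travel down and then up, so the resulting recursion involves the \emph{squares} of the Green function.

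\vspace{2mm}
\noindent$\blacktriangleright$ \emph{First moments against second moments.} Survival gives a lower bound on the sum of the hitting probabilities over a generation. Absence of strong survival gives an upper bound on the sum of their squares. By the first bound, a root that is infected for time $t$ reaches about $t^{1+c}$ vertices. By the second, this must be rare. Harris' inequality, applied to the offspring numbers, handles the dependence on the tree.

\vspace{2mm}
\noindent$\blacktriangleright$ \emph{Chains of stars.} To bound $\lambda_*$ from above, we show that a path of $N$ vertices with $K$ children each holds the infection for time roughly $w_\lambda(K)^N$.

\subsection{Organization}
Section \ref{sec:prelim} collects standard facts. The recursion is developed in Section \ref{sec:local}. Theorem \ref{thm:exact} is proved in Section \ref{sec:exact}. Section \ref{sec:explicit} proves Theorem \ref{thm:explicit} and Corollary \ref{cor:families} from two lemmas on stars, whose proofs are in Section \ref{sec:stars}.

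\subsection{Notations}
The root is $\rho$, and $X_t$ is the set of vertices infected at time $t$. We write $P_\T$ and $E_\T$ for probability and expectation given the tree. The three phases are always understood with respect to $\P$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Graphical representation}
Place recovery marks at rate $1$ on each vertex and arrows at rate $\lambda$ on each directed edge. An \emph{infection path} moves forward in time, may follow arrows, and avoids recovery marks. We write $(x,s)\to(y,t)$ if such a path joins the two points, so that $X_t=\{y:(\rho,0)\to(y,t)\}$. See \cite{L99}.

The process increases with the graph. By time reversal, the events $(x,0)\to(y,t)$ and $(y,0)\to(x,t)$ have the same probability on any fixed graph. Each infection of the root lasts an exponential time. Hence, almost surely, $L=\infty$ exactly when the root is infected at arbitrarily late times.

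We use Watanabe's theorem in the following form \cite[Chapter II]{Br}. If finitely many counting processes, adapted to one filtration, have constant intensities and no common jumps, then they are independent Poisson processes.

\subsection{Galton--Watson trees}
Let $(\xi_x)$ be i.i.d.\ copies of $\xi$, indexed by finite words $x$ of positive integers. The empty word is $\rho$, and $xi\in\T$ if $x\in\T$ and $i\le\xi_x$. Let $|x|$ be the length of $x$. The variables $(\xi_{xy})_y$ generate a tree $\T_x$ rooted at $x$. This tree and its marks are defined whether or not $x\in\T$.

Harris' inequality \cite{H60} states that nonnegative increasing functions of independent variables are positively correlated. It also holds for independent Poisson processes. We apply it mainly to $(\xi_x)$, noting that the $P_\T$-probability that given infection paths exist is increasing in these variables.

To reach generation $n$ by time $t$, the infection must cross $n$ edges of a line of descent in order. The $\P$-probability of this is at most $(\lambda t\,\E\xi)^n/n!$, so the process does not explode. It dies out on any finite tree. Hence, almost surely, it survives if and only if it reaches every generation.

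\section{Local extinction in Galton--Watson trees}\label{sec:local}

This section provides our lower bound on $\lambda_2$.

\begin{theorem}\label{thm:local}
For every $\eta\in(0,1)$ there is $\lambda_0>0$ such that the following holds. If $\lambda\le\lambda_0$, $\sigma\in[\eta,2]$ and
\begin{equation}\label{eq:localhyp}
\lambda^\sigma\,\E\big[\xi e^{(1+\eta)\sigma\lambda^2\xi}\big]\le10^{-4}\eta^4,
\end{equation}
then $\E[(E_\T L)^\sigma]<\infty$. In particular, there is no strong survival.
\end{theorem}

We first derive a recursion on a fixed finite tree, and then average it over the offspring numbers.

\subsection{Busy periods in finite trees}
Let $T$ be a finite tree with root $x$. Following \cite{BNNS}, attach to $x$ a permanently infected parent $x^+$. Call the arrows $x^+\to x$ \emph{entries} and the arrows $x\to x^+$ \emph{exits}. Let $\omega$ consist of the marks of $T$ and the exits.

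Fix a target set $Y\subset T$ with at most one element. An infection path in $T$ is \emph{relevant} if it starts at $x$ at the time of an entry, and ends either at $x$ at the time of an exit or at a vertex of $Y$.

\begin{definition}[Busy period]
Put an entry at $s_0=0$, and let $s_1<s_2<\cdots$ be the later entries. Let $e_k$ be the supremum of $s_k$ and the end times of all relevant paths that start at $s_0,\dots,s_k$. Put
\[
\kappa=\min\{k:s_{k+1}>e_k\},\qquad \ell=e_\kappa.
\]
The \emph{busy period} is $[0,\ell]$. Its \emph{reward set} consists of the times at which $Y$ is reached from $s_0,\dots,s_\kappa$. The measure of this set is denoted by $V$.
\end{definition}

The busy period ends no later than the first time at which all of $T$ is healthy, so $\E\ell<\infty$. Infections may remain in $T$ at time $\ell$, but they never lead to an exit or to $Y$. The next lemma allows us to discard them.

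\begin{lemma}\label{lem:resample}
For each $k$, on an enlarged probability space, there is a copy $\omega^k$ of $\omega$ such that:
\begin{enumerate}
\item $\omega^k$ is jointly independent of all entry times, of $e_0,\dots,e_k$, and of the infection generated by $s_0,\dots,s_k$;
\item every relevant path of $\omega$ that ends after $e_k$ is a relevant path of $\omega^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition on the entry times. Let $Z_t$ be the set reached at time $t$ from $s_0,\dots,s_k$, and let $\mathcal C=\{(v,t):v\in Z_{t-}\}$. Regard each arrow as located at its tail. Take an independent copy $\tilde\omega$ of $\omega$. Let $\omega^k$ agree with $\tilde\omega$ on $\mathcal C$ and with $\omega$ off $\mathcal C$. Let $\hat\omega$ agree with $\omega$ on $\mathcal C$ and with $\tilde\omega$ off $\mathcal C$.

The set $\mathcal C$ is predictable, so every clock of $\omega^k$ and $\hat\omega$ has its original intensity. By Watanabe's theorem, $\omega^k$ and $\hat\omega$ are independent copies of $\omega$. The process $Z$ and the exits that it reaches use only marks on $\mathcal C$, so they are functions of $\hat\omega$. This proves (1).

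If a relevant path meets $\mathcal C$, then its endpoint can be reached from one of $s_0,\dots,s_k$, so it ends by time $e_k$. A relevant path that avoids $\mathcal C$ is unaffected by the change of marks. This proves (2).
\end{proof}

\begin{lemma}\label{lem:cover}
Let the entries form a Poisson process of rate $\lambda$ on $(0,\infty)$. On an enlarged probability space, time can be divided into alternating \emph{off} and \emph{on} periods, starting with an off period, so that:
\begin{enumerate}
\item the periods are independent, the off periods are exponential of rate $\lambda$, and each on period carries a reward set, with length and reward distributed as $(\ell,V)$;
\item the time span of each relevant path lies in a single on period, and if the path ends in $Y$, then its end time belongs to the reward set of that period.
\end{enumerate}
\end{lemma}

\begin{proof}
The first on period is the busy period started by the first entry. Given $\omega$, its end is a stopping time for the entries. So the later entries form a Poisson process independent of this period and its reward.

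By Lemma \ref{lem:resample}(1), applied on each event $\{\kappa=k\}$, the configuration $\omega^\kappa$ is a copy of $\omega$ that is independent of the entries, the period and its reward. By Lemma \ref{lem:resample}(2), it contains every relevant path that starts after the period. Replace $\omega$ by $\omega^\kappa$ and repeat.
\end{proof}

\subsection{The recursion}
Define
\[
z_x=\lambda\,\E\ell\quad\text{for }Y=\emptyset,\qquad\qquad g_x(y)=\lambda\,\E V\quad\text{for }Y=\{y\}.
\]
For a child $v$ of $x$, define $z_v$ and $g_v(y)$ in the same way from its subtree $T_v$. Put $R_x=\prod_v(1+z_v)$, where $v$ ranges over the children of $x$. Let $G(x,y)=\int_0^\infty\P((x,0)\to(y,t))\,dt$ be the Green function of $T$. Looking only at the entry at time $0$ gives
\begin{equation}\label{eq:green}
\lambda G(x,y)\le g_x(y).
\end{equation}

\begin{lemma}\label{lem:recursion}
For every finite tree:
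\begin{enumerate}
\item $z_x\le\lambda R_x$ and $g_x(x)\le\lambda R_x$;
\item $g_x(y)\le\lambda\,g_v(y)\prod_{v'\ne v}(1+z_{v'})$ for each child $v$ and each $y\in T_v$;
\item $z_x/(1+z_x)\le\sum_{y\in T}g_x(y)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $Y$. Apply Lemma \ref{lem:cover} to each $T_v$ with target $Y\cap T_v$, treating all arrows $x\to v$ as entries and all arrows $v\to x$ as exits. The resulting on--off processes are independent of each other and of the recovery marks at $x$. Let $\ell_v$ denote the length of an on period of $T_v$. Let $S$ be the first recovery mark at $x$ at which every subtree is off.

We claim that a relevant path in $T$ that starts before $S$ ends by time $S$. Otherwise, at time $S$ it is not at $x$, so it is in some $T_v$. It came in through an entry of $T_v$, and it stays there until it uses an exit of $T_v$ or ends in $Y$. This piece is relevant for $T_v$, so $T_v$ is on at time $S$, a contradiction. Thus $V\le\ell\le S$. If $Y\subset T_v$, then $V$ is also at most the reward collected by $T_v$ before $S$.

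The off periods are memoryless, so the recovery marks at which every subtree is off are regeneration times. By the renewal theorem, the probability that $T_v$ is off at time $t$ tends to $(1+\lambda\E\ell_v)^{-1}$. Regenerations therefore occur at long-run rate $\prod_v(1+\lambda\E\ell_v)^{-1}$, and
\[
\E S=\prod_v(1+\lambda\E\ell_v).
\]
For $Y=\emptyset$ and $Y=\{x\}$ this equals $R_x$, which proves (1).

For $Y=\{y\}\subset T_v$, the subtree $T_v$ collects reward at long-run rate $g_v(y)/(1+\lambda\E\ell_v)$. By the renewal-reward theorem, its mean reward before $S$ is this rate times $\E S$. The factor belonging to $v$ cancels, which proves (2).

For (3), take $Y=\emptyset$ and put $d=\E e_0$. On $\{\kappa\ge k\}$ we have $s_k\le e_{k-1}$. By Lemma \ref{lem:resample}(2), the increment $e_k-e_{k-1}$ is then at most the duration of the longest relevant path from $s_k$ in $\omega^{k-1}$. This duration has mean $d$ and is independent of $\{\kappa\ge k\}$. Summing over $k$ gives $\E\ell\le d(1+\E\kappa)$. Since $\kappa$ counts the entries in $(0,\ell]$, optional stopping gives $\E\kappa=\lambda\E\ell=z_x$. Hence $z_x/(1+z_x)\le\lambda d$.

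An infection at $y$ leads to an exit with probability at most $\lambda G(y,x)$. By the Markov property,
\[
d=\int_0^\infty\P(e_0>t)\,dt\le\sum_yG(x,y)\,\lambda G(y,x).
\]
Now use the symmetry of $G$ and \eqref{eq:green}.
\end{proof}

Put $\Phi_x=\lambda^2R_x^2+\sum_{y\ne x}g_x(y)^2$. By Lemma \ref{lem:recursion} we have $\sum_yg_x(y)^2\le\Phi_x$, and
\begin{gather}
z_x^2\le\Phi_x,\qquad\qquad \frac{z_x}{1+z_x}\le\Phi_x,\label{eq:R1}\\
\Phi_x\le\lambda^2\Big[\prod_v(1+z_v)^2+\sum_v\Phi_v\prod_{v'\ne v}(1+z_{v'})^2\Big].\label{eq:R2}
\end{gather}

\subsection{Proof of Theorem \ref{thm:local}}
Put $\delta=\eta/4$, $\theta=(1+\delta)\lambda^2$ and $D_x=(\Phi_x-\theta)_+$. We first obtain a recursion for $D$ alone.

By \eqref{eq:R1}, $z\le\Phi+z^2\le2\Phi$. Hence $z^2\le\min(\Phi,4\Phi^2)$. Treating the cases $D\le\theta$ and $D>\theta$ separately gives $z^2\le16\theta^2+2D$. So, for small $\lambda$,
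\[
(1+z)^2\le1+2\Phi+3z^2\le1+2\theta+48\theta^2+8D\le e^{2(1+2\delta)\lambda^2}(1+8D).
\]
Insert this and $\Phi_v\le\theta+D_v$ into \eqref{eq:R2}. If $x$ has $k$ children, then
\[
\Phi_x\le f(k)\prod_v(1+9D_v),\qquad\text{where }f(k)=\lambda^2(1+\theta k)e^{2(1+2\delta)\lambda^2k}.
\]
For $k\le k_0:=\delta/(8\lambda^2)$ we have $f(k)\le\theta$. Therefore
\begin{equation}\label{eq:D}
D_x\le f(k)\Big(\prod_v(1+9D_v)-1\Big)+f(k)\one_{\{k>k_0\}}.
\end{equation}

Let $r=\sigma/2\le1$, and let $b_n=\E(9D_\rho)^r$, computed in $\T$ truncated at depth $n$. Then $b_0=0$. Expand the product in \eqref{eq:D}, and use the subadditivity of $t\mapsto t^r$ and the independence of the subtrees. This gives
\[
b_{n+1}\le9\,\E\Big[f(\xi)^r\big((1+b_n)^\xi-1+\one_{\{\xi>k_0\}}\big)\Big]
\le9\,(b_n+k_0^{-1})\,\E\big[\xi f(\xi)^re^{b_n\xi}\big].
\]
Suppose that $b_n\le\delta\sigma\lambda^2$. Then $b_n+k_0^{-1}\le9\lambda^2/\delta$. Since $1+\theta k\le\delta^{-1}e^{\delta\theta k}$, we also have
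\[
f(k)^re^{b_nk}\le\delta^{-1}\lambda^\sigma e^{(1+4\delta)\sigma\lambda^2k}.
\]
By \eqref{eq:localhyp}, $b_{n+1}\le81\delta^{-2}\cdot10^{-4}\eta^4\lambda^2\le\delta\sigma\lambda^2$. So this bound holds for all $n$.

By \eqref{eq:green}, the Green function of the truncated tree satisfies $(\lambda G(\rho,\rho))^\sigma\le\theta^r+D_\rho^r$. It increases to $E_\T L$ as $n\to\infty$, and monotone convergence completes the proof. \qed

\section{Occupation times under weak survival: Proof of Theorem \ref{thm:exact}}\label{sec:exact}

Define
\[
h(x)=P_\T(x\text{ is ever infected}),\qquad p_t(x)=P_\T(x\in X_t),
\]
both being $0$ when $x\notin\T$. A superscript $(x)$ indicates that a quantity is computed in $\T_x$, starting from $x$. For a set $\Pi$ of words of equal length, let $\Pi^j$ be the set of concatenations of $j$ words from $\Pi$.

\subsection{Moment criteria}
We first pass from hitting probabilities to a fixed time.

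\begin{lemma}\label{lem:time}
Let $\gamma\in\{1,2\}$, and suppose that $\sum_{|x|=n}\E h(x)^\gamma>1$ for some $n\ge1$. Then there are $\mu>1$ and a finite set $\Pi$ of words of length $n$ such that, for every large $j$, some integer $t\ge1$ satisfies
\[
\sum_{x\in\Pi^j}\E\,p_t(x)^\gamma\ge\mu^j.
\]
\end{lemma}

\begin{proof}
Let $h_u(x)$ be the $P_\T$-probability that $x$ is infected by time $u$. Choose a finite $\Pi$ and an integer $u$ with $\mu_0:=\sum_{x\in\Pi}\E h_u(x)^\gamma>1$. The strong Markov property gives $h_{u+u'}(xy)\ge h_u(x)h^{(x)}_{u'}(y)$. By Harris' inequality,
\[
\sum_{x\in\Pi^j}\E h_{ju}(x)^\gamma\ge\mu_0^j.
\]
A newly infected vertex stays infected until the next integer time with probability at least $e^{-1}$. So $h_{ju}(x)\le e\sum_{t=1}^{ju}p_t(x)$. It follows that some $t\le ju$ has $\sum_{x\in\Pi^j}\E p_t(x)^\gamma\ge\mu_0^j/(eju)^\gamma$. Take any $\mu\in(1,\mu_0)$.
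\end{proof}

Part (2) of the next proposition adapts the criterion of Lalley and Sellke for regular trees \cite{LS}; see also \cite[Part I, Section 4]{L99}. Part (1) is close to results of \cite{P92,Hu}.

\begin{proposition}\label{prop:moments}
\begin{enumerate}
\item The process survives if and only if $\sum_{|x|=n}\E h(x)>1$ for some $n$.
\item If $\sum_{|x|=n}\E h(x)^2>1$ for some $n$, then it survives strongly.
\end{enumerate}
\end{proposition}

\begin{proof}
We begin with (2). By Lemma \ref{lem:time}, there are $t$ and a finite set $\Pi$ of words of equal length with $\mu:=\sum_{x\in\Pi}\E p_t(x)^2>1$. Put $r_i=\P(\rho\in X_{2it})$ and $r=\min\{1,(\mu-1)/|\Pi|^2\}$. We show by induction that $r_i\ge r$, starting from $r_0=1$.

Give each $x\in\Pi$ an independent coin with success probability $r/r_i$. Let $B_x$ be the event that this coin succeeds and $(x,t)\to(x,t+2it)$ inside $\T_x$. Under $\P$, the events $B_x$ are independent and have probability $r$. Put
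\[
A_x=\{(\rho,0)\to(x,t)\}\cap B_x\cap\{(x,t+2it)\to(\rho,2t+2it)\}.
\]
The three events use disjoint time intervals, so time reversal gives $P_\T(A_x)=p_t(x)^2P_\T(B_x)$. By Harris' inequality, $\P(A_x)\ge r\,\E p_t(x)^2$. Inclusion--exclusion now gives
\[
r_{i+1}\ge\P\Big(\bigcup_{x\in\Pi}A_x\Big)\ge\mu r-|\Pi|^2r^2\ge r.
\]
So the root is infected at arbitrarily late times with probability at least $r$.

Sufficiency in (1) is proved in the same way. Use $\gamma=1$ and $r_i=\P(X_{it}\ne\emptyset)$, let $B_x$ require that the infection from $(x,t)$ lasts for time $it$ in $\T_x$, and omit the third event in $A_x$.

For necessity, suppose that the process survives. Let $\mathcal E_M$ be the event that, for all large $n$, at least $M$ vertices of generation $n$ are ever infected. With positive probability, $M$ vertices of one generation are infected at time $1$ by paths that do not go below that generation. Each of them may then survive independently in its own subtree. Hence $\P(\mathcal E_M)>0$.

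When generation $n$ is first reached, the subtree of the newly infected vertex is still unexplored. So, given the tree and the marks seen up to that time, $\mathcal E_M$ has probability at least $\P(\mathcal E_M)$. By L\'evy's zero--one law, $\mathcal E_M$ holds almost surely on survival. This is true for every $M$, and Fatou's lemma gives $\sum_{|x|=n}\E h(x)\to\infty$.
\end{proof}

\begin{lemma}\label{lem:links}
If the process survives, then there are integers $n,t\ge1$ and $\beta\in(0,1)$ such that
\[
\sum_{|x|=jn}\P\big(p_{jt}(x)\ge\beta^j\big)\ge(2/\beta)^j\qquad\text{for all }j\ge1.
\]
\end{lemma}

\begin{proof}
By Proposition \ref{prop:moments}(1), Lemma \ref{lem:time} applies with $\gamma=1$. For large $i$ and the corresponding $t$, the function $N(\beta)=\sum_{x\in\Pi^i}\P(p_t(x)\ge\beta)$ satisfies $N\le|\Pi|^i$ and $\int_0^1N(\beta)\,d\beta\ge\mu^i$. If $N(\beta)<2/\beta$ for all $\beta$, this integral is at most $1+2i\log|\Pi|$, which is impossible for large $i$. This proves the case $j=1$. The general case follows from $p_{t+t'}(xy)\ge p_t(x)p^{(x)}_{t'}(y)$ and Harris' inequality.
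\end{proof}

\subsection{Proof of Theorem \ref{thm:exact}}
We claim that on any fixed tree, for any $u>0$ and $b\in(0,1]$,
\begin{equation}\label{eq:attempts}
p_u(x)\ge b\qquad\Longrightarrow\qquad h(x)\ge\tfrac12P_\T\big(L\ge u\lceil1/b\rceil\big).
\end{equation}
Put $N=\lceil1/b\rceil$, $\tau_1=0$ and $\tau_{i+1}=\inf\{t\ge\tau_i+u:\rho\in X_t\}$. If $L\ge uN$, then $\tau_N<\infty$. For $i\le N$, consider the event that $\tau_i<\infty$, that $x$ has not been infected by time $\tau_i$, and that $(\rho,\tau_i)\to(x,\tau_i+u)$. These events are disjoint. By the strong Markov property, each has probability at least $b\,(P_\T(L\ge uN)-h(x))_+$. Summing gives $h(x)\ge P_\T(L\ge uN)-h(x)$, which is \eqref{eq:attempts}.

Suppose that the process survives weakly. Take $n,t,\beta$ from Lemma \ref{lem:links}, and put $t_j=jt\lceil\beta^{-j}\rceil$. Proposition \ref{prop:moments}(2), then \eqref{eq:attempts}, and then Harris' inequality with Lemma \ref{lem:links} give
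\[
1\ge\sum_{|x|=jn}\E h(x)^2
\ge\frac14\sum_{|x|=jn}\E\Big[P_\T(L\ge t_j)^2\,\one_{\{p_{jt}(x)\ge\beta^j\}}\Big]
\ge\frac14\Big(\frac2\beta\Big)^j\,\E\big[P_\T(L\ge t_j)^2\big].
\]
That is, $\P(\min(L,L')\ge t_j)\le4(\beta/2)^j$. Since $t_{j+1}=O((3/(2\beta))^j)$, the tail bound follows, with $c>0$ defined by $(3/(2\beta))^{1+c}=2/\beta$.

If $\lambda_1<\lambda_2$, this applies to every $\lambda\in(\lambda_1,\lambda_2)$, so $\lambda_*\ge\lambda_2$. On the other hand, strong survival gives $\P(L=L'=\infty)>0$, so $\lambda_*\le\lambda_2$ always. Hence $\lambda_2=\max\{\lambda_1,\lambda_*\}$. \qed

\section{The explicit criterion: Proof of Theorem \ref{thm:explicit}}\label{sec:explicit}

\subsection{Two lemmas on stars}
The following estimates are proved in Section \ref{sec:stars}. Start the process from the center of a star with $k$ leaves, and let $\pi_\lambda(k)$ be the probability that a given leaf is ever infected.

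\begin{lemma}\label{lem:leaf}
\begin{enumerate}
\item For every $A>0$, we have $\displaystyle\liminf_{\lambda\to0}\ \inf_{1\le k\le A/\lambda^2}\ \pi_\lambda(k)/w_\lambda(k)\ge1$.
\item For every $\eta\in(0,1)$ there are $c,a_0,\lambda_0>0$ such that
$\pi_\lambda(k)\ge c\min\{1,\lambda e^{(1-\eta)\lambda^2k}\}$
whenever $\lambda\le\lambda_0$ and $\lambda^2k\ge a_0$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:chain}
For every $\eta\in(0,1)$ there is $\lambda_0>0$ such that the following holds. If $\lambda\le\lambda_0$ and some integer $K$ satisfies
\begin{equation}\label{eq:chainhyp}
\lambda^{-1}e^{-(1-\eta)\lambda^2K}\le K\,\P(\xi\ge K)\le1,
\end{equation}
then $\E\min(L,L')=\infty$.
\end{lemma}

\subsection{Proof of Theorem \ref{thm:explicit}}
Choose $\bar\lambda\in(\Lambda(1),\lambda_0)$ with $(1+\ep)\bar\lambda<\Lambda(s)$, and put
\[
\lambda^-=(1+\ep/4)\bar\lambda,\qquad\lambda^+=(1+\ep/2)\bar\lambda,\qquad\lambda'=(1+\ep)\bar\lambda.
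\]
Write $w=w_{\bar\lambda}$ and $w'=w_{\lambda'}$. Then
\begin{equation}\label{eq:two}
\E[\xi\,w(\xi)]\ge1,\qquad\qquad\E[\xi\,w'(\xi)^s]\le1.
\end{equation}
All limits below are taken as $\bar\lambda\to0$ with $\ep$ fixed, and are uniform in $s$ and in the law of $\xi$. We will use the inequality
\begin{equation}\label{eq:room}
(1-\ep/5)(\lambda^-)^2\ge(1+\ep/4)\bar\lambda^2.
\end{equation}
Also, since $F(a)=\int_0^1e^{at}\,dt$, we have $\eta e^{(1-\eta)a}\le F(a)\le e^a$ for every $\eta\in(0,1)$.

\medskip
\noindent\emph{Step 1. In both cases, $\lambda_2\ge\lambda^+$.}
Put $\eta=\ep/10$ and $\sigma=(1+\eta)s\in[\eta,2]$. We have $(1+\eta)^2(\lambda^+)^2\le(1-\eta)(\lambda')^2$. By \eqref{eq:two} and the lower bound on $F$,
\[
(\lambda^+)^\sigma\,\E\big[\xi e^{(1+\eta)\sigma(\lambda^+)^2\xi}\big]
\le(\lambda^+)^\sigma(\eta\lambda')^{-s}\le\eta^{-2}(\lambda^+)^{\eta\ep}\longrightarrow0.
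\]
So Theorem \ref{thm:local} applies at rate $\lambda^+$.

\medskip
\noindent\emph{Step 2. If $s>1$, then $\lambda_1\le\lambda^-$.}
Apply Lemma \ref{lem:leaf}(2) with $\eta=\ep/5$. By \eqref{eq:room}, if $\bar\lambda^2k$ exceeds a constant $A=A(\ep)$, then
\[
\pi_{\lambda^-}(k)\ge c\min\big\{1,\,w(k)e^{\ep\bar\lambda^2k/4}\big\}\ge\min\{c,\,2w(k)\}.
\]
If $\bar\lambda^2k\le A$, then Lemma \ref{lem:leaf}(1) gives $\pi_{\lambda^-}(k)\ge(1-o(1))(1+\ep/4)w(k)$. Hence, for small $\bar\lambda$,
\[
\pi_{\lambda^-}(k)\ge(1+\ep/8)\,w(k)\qquad\text{whenever }w(k)\le c/2.
\]

If instead $w(k)>c/2$, then $\bar\lambda^2k\ge\log(c/(2\bar\lambda))\to\infty$, so $w'(k)/w(k)\ge\frac12e^{2\ep\bar\lambda^2k}\to\infty$. In particular $w'(k)\ge1$, and $w(k)=o(w'(k)^s)$ because $s>1$. By \eqref{eq:two}, these $k$ contribute $o(1)$ to $\E[\xi w(\xi)]$. Therefore, at rate $\lambda^-$,
\[
\sum_{|x|=1}\E h(x)\ge\E[\xi\,\pi_{\lambda^-}(\xi)]\ge(1+\ep/8)(1-o(1))>1.
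\]
The process survives by Proposition \ref{prop:moments}(1). Together with Step 1, this proves part (1).

\medskip
\noindent\emph{Step 3. If $s<1$, then $\lambda_*\le\lambda^-$.}
Let $K_0=\min\{k:w'(k)>1\}$. Then $(\lambda')^2K_0\ge\log(1/\lambda')$, so $\bar\lambda^2K_0\to\infty$. By \eqref{eq:two}, $K\,\P(\xi\ge K)\le1$ for all $K\ge K_0$. For $k<K_0$ we have $(1+\ep)w(k)\le w'(k)\le w'(k)^s$. So \eqref{eq:two} also gives
\begin{equation}\label{eq:hubs}
\E[\xi\,w(\xi);\,\xi\ge K_0]\ge\frac{\ep}{1+\ep}.
\end{equation}

Suppose that the left inequality in \eqref{eq:chainhyp}, with $\lambda=\lambda^-$ and $\eta=\ep/5$, fails for every $K\ge K_0$. By \eqref{eq:room},
\[
e^{\bar\lambda^2K}\,\P(\xi\ge K)\le\frac{e^{-\ep\bar\lambda^2K/4}}{\bar\lambda K_0}\qquad\text{for }K\ge K_0.
\]
Since $kw(k)\le e^{\bar\lambda^2k}/\bar\lambda$, summation by parts bounds the left side of \eqref{eq:hubs} by
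\[
\frac1{\bar\lambda^2K_0}\Big(1+\bar\lambda^2\sum_{K\ge1}e^{-\ep\bar\lambda^2K/4}\Big)\le\frac{1+4/\ep}{\bar\lambda^2K_0}\longrightarrow0.
\]
This contradicts \eqref{eq:hubs}. So Lemma \ref{lem:chain} applies, and $\lambda_*\le\lambda^-<\lambda^+\le\lambda_2$. Theorem \ref{thm:exact} now gives $\lambda_1=\lambda_2>0$, which is part (2). \qed

\subsection{Proof of Corollary \ref{cor:families}}
(1) Fix $a,s>0$ and let $\lambda^2=a(\log K)/K$. The terms with $k\ge K-K/\log K$ give
\[
\chi(\lambda,s)\ge K^{2-\tau+s(a-1/2)-o(1)}.
\]
For an upper bound, use $\chi(\lambda,s)\le\lambda^s\,\E[\xi e^{s\lambda^2\xi}]$. If $\tau<2$, this is at most $K^{2-\tau+s(a-1/2)+o(1)}$. If $\tau>2$, the same bound holds for the terms with $k>K/(4a)$, and the other terms contribute $O(\lambda^sK^{s/4})=o(1)$. Hence
\[
\frac{K\,\Lambda(s)^2}{\log K}\longrightarrow\Big(\frac12+\frac{\tau-2}{s}\Big)_+\qquad\text{as }K\to\infty.
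\]
Apply Theorem \ref{thm:explicit} with $s=1/2$ if $\tau>2$, and with any $s\in(\max\{1,4-2\tau\},2)$ if $\tau<2$.

\medskip
(2) Put $r=m^{-\alpha}$ and $D=m^{1+\alpha}$. Whenever $D(e^t-1)<1$,
\[
\E e^{t\xi}=\big(1-D(e^t-1)\big)^{-r},\qquad\E[\xi e^{t\xi}]=me^t\big(1-D(e^t-1)\big)^{-r-1},
\]
and both are infinite otherwise. So $\chi(\lambda,s)=O(m\lambda^s)$ as long as $s\lambda^2D$ stays below a constant less than $1$. Also $\chi(\lambda,1)=(\E e^{\lambda^2\xi}-1)/\lambda$. For large $m$ we obtain the following.
\begin{itemize}
\item If $\alpha<1$, then $\Lambda(1)\le1/m$ and $\Lambda(1.1)\ge2/m$.
\item If $\alpha=1$, then $\chi(0.8/m,1)\to-\log(0.36)/0.8>1$. So $\Lambda(1)\le0.8/m$, while $\Lambda(1.1)\ge0.9/m$.
\item If $\alpha>1$, choose $s\in(2/(1+\alpha),1)$ and $b\in(1,s^{-1/2})$. Then $\Lambda(1)\le D^{-1/2}$ and $\Lambda(s)\ge bD^{-1/2}$.
\end{itemize}
Theorem \ref{thm:explicit} applies in each case. \qed

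\section{Proof of the lemmas on stars}\label{sec:stars}

Throughout this section, fix $\eta\in(0,1/10)$. It suffices to prove Lemma \ref{lem:leaf}(2) with $6\eta$ in place of $\eta$, and Lemma \ref{lem:chain} with $8\eta$ in place of $\eta$.

\subsection{A single star}
Consider a star with $k$ leaves, and put $a=\lambda^2k$. Record its state as $(j,c)$, where $j$ is the number of infected leaves and $c\in\{0,1\}$ is the state of the center.

We construct this Markov chain in a way that does not distinguish between leaves. The center recovers at rate $1$. For each $l\in\{1,\dots,k\}$ there are three further clocks:
\begin{itemize}
\item one of rate $1$, which lowers $j$ by one if $j\ge l$;
\item one of rate $\lambda$, which raises $j$ by one if $c=1$ and $j<l$;
\item one of rate $\lambda$, which sets $c=1$ if $j\ge l$.
\end{itemize}
All these updates preserve the coordinatewise order. Put
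\[
j_0=\lceil\eta\lambda k\rceil,\qquad j_1=\lfloor(1-2\eta)\lambda k\rfloor,\qquad t_0=\log(2/\eta).
\]
The star is \emph{lit} if $j\ge j_0$, and \emph{full} if $j\ge j_1$ and $c=1$. The \emph{capped chain} starts at $(j_1,1)$ and uses the same clocks, but never raises $j$ above $j_1$. From any time at which the star is full onward, it dominates the capped chain.

\begin{lemma}\label{lem:star}
If $\lambda$ is small enough and $a$ is large enough, depending on $\eta$, then:
\begin{enumerate}
\item for $t\ge1$, the capped chain stays lit during $[0,t]$ with probability at least $1-te^{-(1-6\eta)a}$;
\item if the center is infected at time $0$, then the star is full at time $t_0$ with probability at least $\eta/4$;
\item if the star is lit at time $0$, then the center is infected at time $1$ with probability at least $1/6$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We use a test function of the type introduced in \cite{P92}. Put $b=1+(1-\eta)\lambda$ and $W(j,c)=b^{-j}\eta^{c-1}$. Let $\mathcal L$ be the generator of the capped chain. If $c=0$, then
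\[
\mathcal LW/W=j(b-1)-\lambda j(1-\eta)=0.
\]
If $c=1$ and $j<j_1$, then $\lambda(k-j)/b\ge(1-\eta)\lambda k$, so
\[
\mathcal LW/W=(b-1)\big(j-\lambda(k-j)/b\big)+\eta^{-1}-1\le-\eta(1-\eta)a+\eta^{-1}\le0.
\]
At $(j_1,1)$ we have $\mathcal LW\le2ab^{-j_1}$. Thus $W-2ab^{-j_1}t$ is a supermartingale. When the chain is not lit, $W\ge b^{-\eta\lambda k}$. By optional stopping and $\log b\ge(1-2\eta)\lambda$, the probability of failure is at most
\[
(1+2at)\,b^{\eta\lambda k-j_1}\le2(1+2at)e^{-(1-5\eta)a}\le te^{-(1-6\eta)a}.
\]

(2) With probability $\eta/2$, the center does not recover before $t_0$. In that case the leaves are infected at time $t_0$ independently, each with probability at least $\lambda(1-e^{-t_0})/(1+\lambda)\ge(1-\eta)\lambda$. Since $\lambda k\ge a$ is large, Chebyshev's inequality gives $j\ge j_1$ with probability at least $1/2$.

(3) Each infected leaf stays infected during $[0,1]$ and sends an arrow to the center with probability at least $\lambda/5$. Some leaf does so with probability at least $1-e^{-\eta a/5}\ge1/2$. Independently, the center has no recovery mark in $[0,1]$ with probability $e^{-1}$.
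\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:leaf}]
Remove the given leaf, and let $L_0$ be the total time for which the center is infected in the remaining star. Then $\pi_\lambda(k)=\E[1-e^{-\lambda L_0}]$.

For (2), apply Lemma \ref{lem:star} to the remaining star, with $a=\lambda^2(k-1)$ and $t=\frac12e^{(1-6\eta)a}$. At each time in $[t_0+1,t_0+1+t]$, the center is infected with probability at least $\eta/48$. Concavity of $u\mapsto1-e^{-\lambda u}$ on $[0,t]$ then gives $\pi_\lambda(k)\ge\frac{\eta}{48}(1-e^{-\lambda t})$, as required.

For (1), by compactness it suffices to show that $\liminf\pi_\lambda(k)/\lambda\ge F(a)$ whenever $\lambda\to0$ and $\lambda^2k\to a<\infty$. If $a=0$, this holds because $L_0$ dominates an exponential variable of mean $1$.

If $a>0$, we bound $L_0$ from below by letting each leaf be infected only once, and removing it at its first recovery mark or arrow to the center. Call an infected leaf \emph{loaded} if the arrow comes first. This has probability $\lambda/(1+\lambda)$, independently of the time until removal.

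Run time only while the center is infected. Up to any fixed time on this clock, $o(k)$ leaves are used with probability tending to one. So loaded leaves appear at rate $a+o(1)$, and each disappears at rate $1+\lambda$. A recovery of the center uses up one loaded leaf, or ends the process if there is none.

Hence one plus the number of loaded leaves converges to a chain that starts at $1$ and moves from $n$ to $n+1$ at rate $a$ and to $n-1$ at rate $n$. Its stationary law is Poisson with mean $a$. Its mean hitting time $u$ of $0$ therefore satisfies $e^{-a}=1/(1+au)$, so $u=F(a)$. Fatou's lemma completes the proof.
\end{proof}

\subsection{Proof of Lemma \ref{lem:chain}}
Put $q=\P(\xi\ge K)$, $k=K-1$, $a=\lambda^2k$ and $\delta=\lambda^{-1}e^{-(1-7\eta)a}$. The hypothesis \eqref{eq:chainhyp}, with $8\eta$ in place of $\eta$, gives $\lambda^2K\ge\log(1/\lambda)$ and
\begin{equation}\label{eq:delta}
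\delta\le e\lambda^\eta\,qK\le e\lambda^\eta.
\end{equation}
So, as $\lambda\to0$, we have $a\to\infty$ and $\delta\to0$ uniformly in $K$.

Consider a chain of $N$ stars with $k$ leaves each, whose centers form a path starting at $\rho$. Drive each star by its own clocks as above, and add the usual arrows between adjacent centers.

\medskip
\noindent\emph{Step 1. Comparison with oriented percolation.}
Put $t_1=t_0+2$. Let $i$ and $i'$ be equal or adjacent stars. Run the process on these stars alone during an interval of length $t_1$, starting with star $i$ in state $(j_0,0)$ and nothing else infected. Call the interval \emph{successful for $(i,i')$} if star $i'$ is full at its end.

An infected center is still infected one time unit later with probability at least $e^{-1}$. A given adjacent center is infected at that time with probability at least $e^{-2}(1-e^{-\lambda})$. By Lemma \ref{lem:star}(2) and (3), an interval is therefore successful with probability at least $c_1\lambda$, where $c_1=c_1(\eta)>0$.

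Put $H=t_1\lceil a/(c_1\lambda)\rceil$. Call $[nH,(n+1)H]$ \emph{block $n$}, and divide it into intervals of length $t_1$. The probability that none of them is successful for a given pair is at most $e^{-a}$. Call the site $(i,n)$
\begin{itemize}
\item \emph{closed} if the capped chain of star $i$, started at time $nH$, fails to stay lit until time $(n+2)H$, or if block $n+1$ has no successful interval for $(i,i)$;
\item \emph{bad} if it is closed, or if for some adjacent star $i'$, block $n+1$ has no successful interval for $(i,i')$.
\end{itemize}
By Lemma \ref{lem:star}(1), a site is bad with probability at most $2He^{-(1-6\eta)a}+3e^{-a}\le\delta$.

Whether $(i,n)$ is closed depends only on the clocks of star $i$. Whether it is bad depends only on stars $i-1,i,i+1$ and the arrows between them, during blocks $n$ and $n+1$.

Allow a step from $(i,n)$ to $(i,n+1)$ if $(i,n)$ is not closed, and to $(i\pm1,n+1)$ if it is not bad. Suppose that star $i$ is full at some time in block $n$, and that the step to $(i',n+1)$ is allowed. Then star $i$ is lit throughout block $n+1$, and so star $i'$ is full at some time in that block.

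\medskip
\noindent\emph{Step 2. The contour estimate.}
We claim that, for an absolute constant $C$ and all $M\ge1$,
\begin{equation}\label{eq:contour}
\P(\text{no allowed path joins row }0\text{ to row }M)\le M(C\delta)^N.
\end{equation}
We use the classical contour method \cite{D84}, keeping the full power $\delta^N$.

View the sites of $\{1,\dots,N\}\times\{0,\dots,M\}$ as unit squares. Color black those that can be reached from row $0$, and color the others white. Suppose that row $M$ is white. Orient each side shared by a black and a white square so that the black square is on its right. At an interior corner, equally many oriented sides enter and leave. Along the left boundary, one more leaves than enters. So there is a self-avoiding oriented path from the left boundary to the right boundary.

Let this path have $l$ steps, of which $n_E$ go east and $n_W\le n_E$ go west. Let $n_B$ count the vertical steps whose black square is bad. The square below an east step is closed, and every column contains an east step. If the black square of a vertical step is not bad, then the two squares above its upper end are black, so the step is adjacent in the path to a west step. Hence
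\[
l\le n_E+3n_W+n_B\le4(n_E+n_B).
\]
Each square accounts for at most three of the steps counted by $n_E+n_B$. So at least $l/12$ of the squares on the right of the path are bad. At least $l/72$ of these have the same column modulo $3$ and the same row modulo $2$, and such squares are bad independently.

A given path of length $l$ therefore occurs with probability at most $\min\{\delta^N,2^l\delta^{l/72}\}$. There are at most $M3^l$ such paths. Use the first bound for $l\le72N$ and the second for $l>72N$. Once $6\delta^{1/72}\le1/2$, summing gives \eqref{eq:contour}.

\medskip
\noindent\emph{Step 3. The occupation time of the root.}
Take $\lambda$ so small that $C\delta\le1/2$. Let $N$ be large, and put $M=\lfloor\frac12(C\delta)^{-N}\rfloor$. Fix $1\le n\le M$. By \eqref{eq:contour}, there are $i,i'$ such that an allowed path joins $(i,N)$ to $(i',N+n)$ with probability at least $1/(2N^2)$. This path extends to one from $(1,0)$ to $(1,2N+n)$ if $2N$ specified sites are not bad.

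These events, and the event that star $1$ is full at time $t_0$, increase with the infection clocks and decrease with the recovery clocks. By Harris' inequality, starting from the root alone, star $1$ is full at some time in block $2N+n$ with probability at least
\[
\frac\eta4\cdot\frac{(1-\delta)^{2N}}{2N^2}\ge2^{-N}.
\]
After the first such time, the root stays infected for one more time unit with probability $e^{-1}$.

Let $\tilde L$ be the time that the root spends infected before $(M+2N+2)H$. Each instant belongs to at most two of the time units just counted. So $\E\tilde L\ge2^{-N}M/(2e)$, while $\tilde L\le2MH$. For an independent copy $\tilde L'$ on the same chain,
\begin{equation}\label{eq:replica}
\E\min(\tilde L,\tilde L')\ge\frac{(\E\tilde L)^2}{2MH}\ge\frac{4^{-N}M}{8e^2H}.
\end{equation}

\medskip
\noindent\emph{Step 4. Finding the chain in $\T$.}
The root has at least $K$ children with probability $q$. Given a vertex with at least $K$ children, one of its first $K$ children has the same property with probability $1-(1-q)^K\ge qK/2$. Take that child as the next center and the other $K-1$ as leaves. Thus $\T$ contains the chain with probability at least $q(qK/2)^{N-1}$. By monotonicity and \eqref{eq:replica},
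\[
\E\min(L,L')\ge c'\Big(\frac{qK}{8C\delta}\Big)^N
\]
for all large $N$, where $c'>0$ does not depend on $N$. By \eqref{eq:delta}, the base exceeds $1$ when $\lambda$ is small. Letting $N\to\infty$ completes the proof. \qed

\end{document}
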